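\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\iprod}{\mathbin{\lrcorner}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}

\title{Force-free magnetic fields confined by a uniform pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct smoothly bounded solid tori in $\R^3$ carrying an eigenfield of the curl operator which is tangent to the boundary and has constant nonzero length there. Thus a force-free magnetic field can be held in equilibrium by a uniform ambient pressure alone, and there are compactly supported steady Euler flows which consist of a Beltrami flow enclosed by one smooth vortex sheet. The tori are obtained by bending a periodic tube in which a high-frequency wave cancels the magnetic tension. The required nondegeneracy is proved by analytic continuation to a complex eigenvalue at which the round cylinder has no tension.
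\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the overdetermined boundary value problem
\begin{equation}\label{eq:main}
\curl u=\lambda u\ \text{ in }\Omega,\qquad u\cdot\nu=0\ \text{ and }\ |u|=1\ \text{ on }\partial\Omega .
\end{equation}
Here $\lambda\neq0$ is a real constant, $\nu$ is the outward unit normal, and the unknowns are a bounded domain $\Omega\subset\R^3$ with $C^\infty$ boundary and a vector field $u\in C^\infty(\overline\Omega,\R^3)$.

In plasma physics, the first two equations describe the relaxed, or force-free, magnetic fields of Woltjer and Taylor (\cite{Wo}, \cite{Ta}). The third says that the magnetic pressure on the boundary equals the uniform pressure of an unmagnetized gas outside. A solution is therefore a force-free magnetic bubble which needs no walls and no coils. Braithwaite \cite{Br} identified force-free equilibria with a pressure jump on the boundary as the form that magnetically dominated bubbles in the intracluster medium should take, and left their investigation to future work. In hydrodynamics, \eqref{eq:main} describes a steady drop of ideal fluid in Beltrami motion, without gravity or surface tension.

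The same problem arises in spectral geometry. Cantarella, DeTurck, Gluck and Teytel \cite{CDGT} showed that a smooth domain which maximizes helicity at given energy and volume must carry a solution of \eqref{eq:main}. This necessary condition also holds for minimizers of the first curl eigenvalue with zero flux (\cite{EP}, \cite{Ge}), where it has been used to exclude axisymmetric domains (see also \cite{Ax}), and for all Lagrangian boundary conditions \cite{GK}.

To our knowledge, it has remained undecided whether \eqref{eq:main} has any solution.

\subsection{The setup}
By the Poincar\'e--Hopf theorem, every boundary component of a solution is a torus. This rules out the classical spheromak \cite{CK}. The obvious next candidate is a thin ring modelled on Lundquist's field $J_1(\lambda r)e_\theta+J_0(\lambda r)e_z$ in an infinite cylinder \cite{Lu}. However, this cylinder is under positive tension for every real $\lambda$, see \eqref{eq:cyltension}, and nothing in \eqref{eq:main} prevents such a ring from contracting.

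The known confined equilibria use an additional force. Pressure gradients are present in the spherical bubbles of \cite{GBL} and in the compactly supported flows of Gavrilov \cite{Ga} (see also \cite{CLV}, \cite{EF}). The closest result is due to Dom\'inguez-V\'azquez, Enciso and Peralta-Salas \cite{DEP}. They satisfy both boundary conditions in \eqref{eq:main} on thin axisymmetric tori, with steady Euler flows whose Bernoulli function is not constant; see \cite{PW} for an unbounded helical counterpart. Enciso, Luque and Peralta-Salas \cite{ELP} construct force-free equilibria with a free boundary, which are held by the vacuum field of an external current sheet. On the rigidity side, a smooth Beltrami flow of finite energy on all of $\R^3$ vanishes (\cite{Na}, \cite{CC}).

\subsection{Statement of results}
We write $\II(u,u)=u\cdot\nabla_u\nu$ for the second fundamental form of the boundary.

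\begin{theorem}\label{thm:main}
For every real $\lambda\ne0$ and every sufficiently large integer $N$, problem \eqref{eq:main} has a smooth solution $(\Omega,u)$ with the following properties.
\begin{enumerate}
\item $\Omega$ is a solid torus, and $(\Omega,u)$ is invariant under a rotation by $2\pi/N$.
\item Only finitely many isometries of $\R^3$ preserve $\Omega$.
\item $\II(u,u)>0$ everywhere on $\partial\Omega$.
\end{enumerate}
\end{theorem}

The tensor $u\otimes u-\frac12(|u|^2-1)\,\mathrm{Id}$ is divergence free in $\Omega$ and annihilates $\nu$. Its extension by zero is thus divergence free in $\R^3$, which gives the following consequence.

\begin{corollary}
Let $(\Omega,u)$ be as in Theorem \ref{thm:main}. Then $u\,1_\Omega$ is a compactly supported weak solution of the steady Euler equations on $\R^3$, with pressure $\frac12(1-|u|^2)1_\Omega$. It is also a weak magnetohydrostatic equilibrium on $\R^3$ whose plasma pressure is $0$ in $\Omega$ and $\frac12$ outside.
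\end{corollary}

On $\partial\Omega$, the field $u$ defines a closed $1$-form without zeros. Its cohomology class spans a Lagrangian line, so $u$ is an eigenfield of one of the self-adjoint curl operators of \cite{HKT}. Theorem \ref{thm:main} thus shows that the pointwise condition for optimal domains can be met by a smooth domain. We do not claim that our domains are optimal or stable. Their boundary condition is neither the zero-flux condition nor that of \cite{CDGT}, and the existence of smooth optimal domains is not decided here.

The proof has three steps. First we add to Lundquist's field, with $\lambda$ large, a wave whose wave vector is almost parallel to the axis. Such a wave can have size $1$ inside the cylinder and size $1/\lambda$ on its boundary. It barely moves the boundary, but its pressure can cancel the tension. Next we show that the resulting periodic tubes are nondegenerate. We continue them analytically to a complex value of $\lambda$ at which the round cylinder has zero tension, so that the wave is absent and the kernel can be computed explicitly. Finally we bend the tube with the Nash--Moser theorem. The linearized problem is not elliptic, but the sign of $\II(u,u)$ prevents small divisors.

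Several ingredients have precedents. Periodic domains bifurcating from a cylinder were found for a scalar overdetermined problem by Sicbaldi \cite{Sic}, and our division by the amplitude is that of Crandall and Rabinowitz \cite{CR}. The tension plays the role of the force in the balancing formulas for surfaces of constant mean curvature (\cite{KKS}, \cite{Ka}). Bending one period cell of a straight equilibrium around a circle is also the strategy of G\'omez-Serrano, Liehr and Taylor \cite{GLT} in their work on Grad's conjecture. From Greilhuber and Kepplinger \cite{GK} we take the formulation of curl on metric-independent spaces of $2$-forms, in which it depends analytically on the domain.

\subsection{Organization of this paper}
Section \ref{sec:prelim} sets up the problem on one period of a tube and derives the variation and balancing formulas. Straight tubes without tension are constructed in Section \ref{sec:straight}, and Section \ref{sec:nondeg} shows that all but countably many of them are nondegenerate. In Section \ref{sec:linear} we invert the linearized problem with tame estimates. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:closing}.

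\section{Preliminary observations}\label{sec:prelim}

\subsection{Periodic tubes}
Let $\T=\R/2\pi\mathbb Z$. On $\R^2\times\T$ we use coordinates $(x,y,\zeta)$, with $x+iy=re^{i\theta}$, and the flat metrics
\[
g_{k,\delta}=dx^2+dy^2+(k^{-1}+\delta x)^2d\zeta^2,\qquad k>0 .
\]
For $\delta=0$ we put $z=\zeta/k$, so that $(r,\theta,z)$ are cylindrical coordinates. For $\delta=1/N$, the map
\begin{equation}\label{eq:embedding}
(x,y,\zeta)\mapsto\Big(\big(\tfrac Nk+x\big)\cos\tfrac\zeta N,\ y,\ \big(\tfrac Nk+x\big)\sin\tfrac\zeta N\Big)
\end{equation}
is an orientation-preserving isometric embedding of the $N$-fold cover of $\{x>-N/k\}$ into $\R^3$.

Our reference domain is the solid torus $M=\{x^2+y^2\le1\}\times\T$. We denote its radial coordinate by $\rho$, and the inclusion of $\partial M=\T^2$ by $\iota$. Throughout, $h>0$ is a small number with $1/h\in\pi\mathbb N$, and $s=(\rho-1)/h$. Fix a smooth function $\chi(s)$ which vanishes for $s\le-\frac12$ and equals $1$ near $0$. If $f\in C^\infty(\T^2)$ and $|f|/h$ is small, then
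\[
r=\rho+\chi(s)f(\theta,\zeta)
\]
defines a diffeomorphism $\Phi_f$ from $M$ onto $\{r\le1+f\}$. We identify the two sets by $\Phi_f$ and work with the metric $g=\Phi_f^*g_{k,\delta}$ on $M$.

We write $\|\cdot\|_\ell$ and $|\cdot|_\ell$ for fixed norms on $H^\ell(M)$ and $H^\ell(\partial M)$, and $\langle\cdot\rangle$ for the mean value over $\T$ or $\T^2$. Vector fields are identified with $1$-forms by means of $g$.

\subsection{Fields with prescribed flux}
We use two theorems of Hamilton \cite{Ha}. By Theorem II.3.1.1 there, if a smooth tame family of linear maps is invertible and the family of inverses is continuous and tame, then the latter is smooth tame. Continuity follows from the tame estimates and the identity $A^{-1}-B^{-1}=A^{-1}(B-A)B^{-1}$. By Theorem III.1.1.1, the Nash--Moser theorem, a smooth tame map between tame Fr\'echet spaces has smooth local inverses if its derivatives on an open set have a smooth tame family of inverses.

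As in \cite[Section 2]{GK}, let $H^1_\Sigma$ be the space of closed $2$-forms $B$ of class $H^1$ on $M$ with $\iota^*B=0$ and with zero flux through the discs $\{\zeta=\mathrm{const}\}$. Let $L^2_{cl}$ be the space of closed $2$-forms of class $L^2$. Neither space depends on the metric. By Hodge theory \cite{Sc}, $d\star_g:H^1_\Sigma\to L^2_{cl}$ is an isomorphism for every smooth metric $g$. Hence
\[
T_g=d\star_g-\lambda:H^1_\Sigma\to L^2_{cl}
\]
is a Fredholm operator of index zero.

\begin{lemma}\label{lem:field}
Let $\lambda\neq0$ be real and suppose that $T_{g_0}$ is injective. For all smooth $g$ in a $C^2$-neighborhood of $g_0$, the operator $T_g$ is invertible, $T_g^{-1}$ preserves smoothness, and
\begin{equation}\label{eq:tameT}
\|B\|_{\ell+1}\le C_\ell\big(\|T_gB\|_\ell+\|g\|_{C^{\ell+1}}\|T_gB\|_0\big),\qquad \ell=0,1,2,\dots
\end{equation}
There is a unique $1$-form $u=u(g)$ with
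\begin{equation}\label{eq:field}
du=\lambda\star_gu,\qquad \iota^*{\star_g}u=0,\qquad \int_{\partial M\cap\{\zeta=0\}}u=2\pi,
\end{equation}
and the map $g\mapsto u(g)$ is smooth tame.
\end{lemma}

\begin{proof}
The operator $T_g$ depends continuously on $g\in C^1$. This gives invertibility and the case $\ell=0$. Flows of vector fields tangent to $\partial M$ preserve $H^1_\Sigma$. We may therefore apply the case $\ell=0$ to $\ell$-fold Lie derivatives of $B$ along such fields, using difference quotients to obtain regularity. Near $\partial M$, the forms $dB$ and $d\star_gB$ give the $\rho$-derivatives of the tangential parts of $B$ and $\star_gB$ in terms of tangential derivatives, and these parts determine $B$. Altogether,
\[
\|B\|_{\ell+1}\le C_\ell\Big(\|T_gB\|_\ell+\sum_{i=1}^{\ell+1}\|g\|_{C^i}\|B\|_{\ell+1-i}\Big).
\]
By interpolation, the sum is at most $\varepsilon\|B\|_{\ell+1}+C_{\ell,\varepsilon}\|g\|_{C^{\ell+1}}\|B\|_0$, which proves \eqref{eq:tameT}.

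By Stokes' theorem, the last condition in \eqref{eq:field} says that $\star_gu$ has flux $2\pi/\lambda$. With $B_0=\frac2\lambda dx\wedge dy$, the system is thus equivalent to $\star_gu=B_0-T_g^{-1}(d\star_gB_0-\lambda B_0)$.
\end{proof}

\subsection{Moving the boundary}
Let $g=\Phi_f^*g_{k,\delta}$ be a metric to which Lemma \ref{lem:field} applies, and let $u=u(g)$. Let $U=U^\theta\partial_\theta+U^\zeta\partial_\zeta$ be the restriction of the vector field $u$ to $\partial M$. On $\partial M$ we set
\[
a=(1+f)(k^{-1}+\delta x),\qquad \beta=-\frac1{2a}\,\partial_r|u|^2 .
\]
Since $\nabla_uu=\frac12\nabla|u|^2$, we have $\partial_\nu|u|^2=-2\,\II(u,u)$. Consequently,
\begin{equation}\label{eq:beta}
\beta=a^{-1}(e_r\cdot\nu)\,\II(u,u)\qquad\text{if $|u|$ is constant on }\partial M .
\end{equation}

\begin{lemma}\label{lem:variation}
Vary $f$ in the direction $\dot f$, and put $\xi=a\dot f$. Then the variation of $|u|^2$ on $\partial M$ equals $2(v(U)-\beta\xi)$, where $v$ is a smooth $1$-form which depends linearly on $\xi$ and satisfies
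\[
dv=\lambda\star v,\qquad \iota^*{\star}v=d\big(\xi\,U\iprod(d\theta\wedge d\zeta)\big),\qquad \int_D\star v=\int_{\partial D}\xi\,U\iprod(d\theta\wedge d\zeta)
\]
for every disc $D=\{\zeta=\mathrm{const}\}$.
\end{lemma}

\begin{proof}
The variation of $g$ is $\mathcal L_Xg$, where $X=\chi\dot f\,\partial_r$. Put $B=\star u$ and $v=\dot u-\mathcal L_Xu$. Then
\[
\star v=\dot B-\mathcal L_XB=\dot B-d(X\iprod B),
\]
so $dv=\lambda\star v$. The other two identities follow from $\dot B\in H^1_\Sigma$ and $\iota^*(X\iprod B)=-\xi\,U\iprod(d\theta\wedge d\zeta)$. Finally, the variation of $|u|^2$ is $2\,u\cdot v+X|u|^2$.
\end{proof}

\subsection{The balancing formula}
Let $u_\parallel$ be the component of $u$ along the unit vector in the $\zeta$-direction of $g_{k,\delta}$. Given a constant $Q$, we define the \emph{tension} by
\begin{equation}\label{eq:tension}
\mathcal T=\frac1{2\pi^2}\int_{\{r\le1+f\}}\big(Q+2u_\parallel^2-|u|^2\big)\,dx\,dy\,d\zeta .
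\end{equation}

\begin{lemma}\label{lem:balance}
With $\nu_x=\nu\cdot\partial_x$, every solution of \eqref{eq:field} satisfies
\[
\int_{\partial M}(|u|^2-Q)\,\nu_x\,dS=-2\pi^2\delta\,\mathcal T .
\]
\end{lemma}

\begin{proof}
The symmetric tensor $2u\otimes u-(|u|^2-Q)g$ is divergence free and maps $\nu$ to $-(|u|^2-Q)\nu$. Contract it with $\partial_x$ and apply the divergence theorem, using $\frac12\mathcal L_{\partial_x}g_{k,\delta}=\delta(k^{-1}+\delta x)\,d\zeta^2$.
\end{proof}

\subsection{Bessel functions}
The facts used here can be found in \cite{Wa}. The zeros of $J_m$, $m\ge0$, are real. We denote the positive ones by $j_{m,1}<j_{m,2}<\dots$, and recall that $j_{m,1}$ increases with $m$. We abbreviate $j=j_{1,1}=3.83\ldots$ and put
\begin{equation}\label{eq:G}
G_m(\alpha)=\frac{J_{m+1}(\alpha)}{\alpha J_m(\alpha)}=\sum_{l\ge1}\frac2{j_{m,l}^2-\alpha^2}.
\end{equation}
Then
\begin{equation}\label{eq:Grec}
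G_m(0)=\frac1{2m+2},\qquad \alpha^2G_m=2m-\frac1{G_{m-1}} .
\end{equation}
We let $\lambda$ range over the connected open set
\[
\Lambda=h^{-1}+\Big(\{2<\re w<2.1,\ -1<\im w<2\}\cup\{|\re w|<3,\ 1<\im w<\log h^{-1}\}\Big),
\]
and we write
\[
I=\Lambda\cap\R,\qquad t=t(\lambda)=J_0(\lambda)/J_1(\lambda).
\]
The symbols $o(\cdot)$ and $O(\cdot)$ refer to $h\to0$ and are uniform in all other parameters and indices. Note that $h\lambda=1+o(1)$ on $\Lambda$.

\begin{lemma}\label{lem:bessel}
For small $h$, the values of $t$ on $\Lambda$ lie in a fixed compact subset of $\{|t|<2\}\setminus(-\infty,0]$, and $\frac14<t<\frac25$ on $I$. There is a nonreal $\lambda_*\in\Lambda$ at which
\[
1+t^2+2t/\lambda=0\qquad\text{and}\qquad t=-i+o(1).
\]
\end{lemma}

\begin{proof}
With $\vartheta=\lambda-\pi/4$, Hankel's expansions read
\[
\sqrt{\tfrac{\pi\lambda}2}\,J_0(\lambda)=\cos\vartheta+\frac{\sin\vartheta}{8\lambda}+O(h^2e^{|\im\lambda|}),\qquad
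\sqrt{\tfrac{\pi\lambda}2}\,J_1(\lambda)=\sin\vartheta+\frac{3\cos\vartheta}{8\lambda}+O(h^2e^{|\im\lambda|}).
\]
Hence $t=\cot\vartheta+o(1)$ on $\Lambda$. On the first rectangle, $|\cot\vartheta|<1$ and $\re\cot\vartheta$ is bounded below by a positive constant. On the second, $|\cot\vartheta|\le\coth1$ and $\im\cot\vartheta\le-\tanh1$. On $I$ we have $0.26<\cot\vartheta<0.38$. This proves the first statement. Moreover,
\[
\frac\pi2\big(\lambda(J_0^2+J_1^2)+2J_0J_1\big)=1-\frac{3\cos2\lambda}{2\lambda}+O(h^2e^{2|\im\lambda|}).
\]
For $\lambda=h^{-1}+\frac i2\log\frac4{3h}+w$ with $|w|\le1$, the right side is $1-e^{-2iw}+o(1)$. Rouch\'e's theorem gives $\lambda_*$, and $\cot\vartheta\to-i$ as $\im\vartheta\to\infty$.
\end{proof}

\section{Straight tubes without tension}\label{sec:straight}

In this section $\delta=0$, and $f$ is an even function of $\zeta$ alone. An axisymmetric field with $\curl u=\lambda u$ is determined by $\Psi=ru_\theta$ through
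\[
u=\frac1{\lambda r}\big(-\Psi_z\,e_r+\lambda\Psi\,e_\theta+\Psi_r\,e_z\big).
\]
It solves \eqref{eq:field} and has $|u|^2=Q$ on the boundary if and only if
\begin{equation}\label{eq:GS}
\begin{aligned}
\Psi_{rr}-r^{-1}\Psi_r+\Psi_{zz}+\lambda^2\Psi&=0&&\text{for }r<1+f,\\
\Psi=1,\qquad r^{-2}\big(1+\lambda^{-2}(\Psi_r^2+\Psi_z^2)\big)&=Q&&\text{for }r=1+f .
\end{aligned}
\end{equation}
Lundquist's solution is $\Psi^\circ=rJ_1(\lambda r)/J_1(\lambda)$, with $f=0$ and $Q=1+t^2$.

\subsection{A holomorphic family of solutions}
Let $\lambda\in\Lambda$ and $b\in\C$ with $|b|<10$. In the layer $-1\le s\le0$ we make the ansatz
\begin{equation}\label{eq:ansatz}
f=h^2b\,\eta,\qquad \eta=\cos\zeta+\tilde\eta(\zeta),\qquad \Psi=\Psi^\circ(r)+hb\,W(s,\zeta),\qquad Q=1+t^2+hb\,q,
\end{equation}
where $\tilde\eta$ contains only the modes $\cos n\zeta$ with $n\ge2$. For complex values of the unknowns, we give \eqref{eq:GS} a meaning by the formulas
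\[
r=1+h(s+hb\chi\eta),\qquad h\partial_r=(1+hb\chi'\eta)^{-1}\partial_s,\qquad h\partial_z=hk\big(\partial_\zeta-hb\chi\eta'\,h\partial_r\big).
\]

We parametrize the wave number $k$ by $\gamma\in\C$ with $|\gamma|<3$. Since $j$ is a simple zero of $G_0$, we can define
\[
G_0(\alpha_1)=h\gamma,\quad \alpha_1=j+O(h),\qquad k=\lambda\sqrt{1-\alpha_1^2/\lambda^2},\qquad \alpha_n^2=\lambda^2-n^2k^2 .
\]
A solution of the differential equation in \eqref{eq:GS} is regular on the axis when its $n$-th cosine coefficient is a multiple of $rJ_1(\alpha_nr)$ for each $n$. Let $Z_n(s)$ be this function at $r=1+hs$, normalized by $Z_0(0)=1$, $Z_1'(0)=1$, and $Z_n(-1)=1$ for $n\ge2$. Then $Z_0'(0)=h\lambda t$ and $Z_1(0)=\gamma$. We have
\begin{equation}\label{eq:Z}
Z_0=\cos s+t\sin s+o(1),\qquad Z_1=s+\gamma+o(1),\qquad Z_n'(-1)=\sqrt{n^2-1}\,(1+o(1))\quad(n\ge2).
\end{equation}
The first two relations hold on the complex disc $|s|\le2$, by the differential equations for $Z_0$ and $Z_1$. For the third, choose $h\alpha_n=i\sqrt{n^2-1}\,(1+o(1))$ and note that $Z_n'/Z_n=h\alpha_nJ_0(\alpha_nr)/J_1(\alpha_nr)$, where the quotient of Bessel functions is $-i+o(1)$.

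For $\mathbf x=(W,\tilde\eta,q,\gamma)$, with $W=\sum_{n\ge0} W_n(s)\cos n\zeta$, define $\mathcal G(\mathbf x)$ by its components
\begin{align*}
\mathcal G_1&=h^2\big(\partial_r^2-r^{-1}\partial_r+\partial_z^2+\lambda^2\big)W,\\
\mathcal G_2&=(hb)^{-1}(\Psi-1)\big|_{s=0},\\
\mathcal G_3&=(hb)^{-1}\Big(r^{-2}\big(1+\lambda^{-2}(\Psi_r^2+\Psi_z^2)\big)-Q\Big)\Big|_{s=0},\\
\mathcal G_4&=\sum_{n\ge0}\big(Z_nW_n'-Z_n'W_n\big)(-1)\cos n\zeta .
\end{align*}
The singularities at $b=0$ are removable, and there
\begin{equation}\label{eq:bzero}
\mathcal G_2=W|_{s=0}+h\lambda t\,\eta,\qquad \mathcal G_3=\frac{2t}{h\lambda}W_s|_{s=0}-2h(1+\lambda t)\eta-q .
\end{equation}

Let $A^\ell$ be the Banach algebra of series $\sum c_n\cos n\zeta$ with norm $\sum(1+n)^\ell|c_n|$. Define $\hat A^\ell$ in the same way, with coefficients $c_n\in C([-1,0])$ measured in the supremum norm. We take $\mathbf x$ in the Banach space given by $\partial_s^iW\in\hat A^{4-i}$ for $i=0,1,2$, $\tilde\eta\in A^4$ and $q,\gamma\in\C$. Then $\mathcal G$ takes values in $\hat A^2\times A^4\times A^3\times A^3$. Put
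\[
\mathbf x_t=\big((s-t)\cos\zeta,\ 0,\ 0,\ -t\big).
\]

\begin{proposition}\label{prop:family}
Let $h$ be small. For $\lambda\in\Lambda$ and $|b|<10$, the map $\mathcal G$ has a zero $\mathbf x(\lambda,b)=\mathbf x_t+o(1)$ at which $D\mathcal G$ is invertible. It is holomorphic in $(\lambda,b)$, and real when $(\lambda,b)$ is real. Replacing $b$ by $-b$ shifts $f$ and $\Psi$ by $\pi$ in $\zeta$ and leaves $k$ and $Q$ unchanged. For $b=0$,
\begin{equation}\label{eq:dispersion}
G_0(\alpha_1)=-\frac{t^2}{1+\lambda t}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathbf x$ lie in the unit ball around $\mathbf x_t$. As functions of $\varepsilon=hb$, the expressions $\mathcal G_1$, $\varepsilon\mathcal G_2$ and $\varepsilon\mathcal G_3$ are holomorphic and uniformly bounded on a disc whose radius does not depend on $h$. The last two vanish at $\varepsilon=0$. By Cauchy's estimates, $\mathcal G$ differs from its value at $b=0$ by $O(h)$. By \eqref{eq:Z} and \eqref{eq:bzero}, it follows that $\mathcal G=\mathcal G^0+o(1)$, where
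\[
\mathcal G^0_1=W_{ss}+W_{\zeta\zeta}+W,\qquad \mathcal G^0_2=W|_{s=0}+t\eta,\qquad \mathcal G^0_3=2t\big(W_s|_{s=0}-\eta\big)-q,
\]
and $\mathcal G_4^0$ is obtained by dropping the errors in \eqref{eq:Z}. By Cauchy's estimates again, $D\mathcal G=D\mathcal G^0+o(1)$ on the ball of radius $\frac12$. Substitution shows that $\mathcal G^0(\mathbf x_t)=0$.

We claim that $D\mathcal G^0(\mathbf x_t)$ has an inverse which is bounded uniformly in $t$. It acts separately on each cosine mode. For $n=0$ and $n=1$ it is a second-order ordinary differential operator with three boundary conditions and one additional unknown, namely $\dot q$ or $\dot\gamma$. It therefore has index zero, and it suffices to check injectivity. For $n=0$, the fourth component makes $\dot W_0$ a multiple of $\cos s+t\sin s$. The second then gives $\dot W_0=0$, and the third $\dot q=0$. For $n=1$, the first three components give $\dot W_1=0$, and the fourth gives $\dot\gamma=0$.

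For $n\ge2$, put $\kappa=\sqrt{n^2-1}$. Omitting dots, we have to solve
\begin{gather*}
W_n''-\kappa^2W_n=F,\qquad W_n(0)+t\eta_n=y_2,\\
2t\big(W_n'(0)-\eta_n\big)=y_3,\qquad W_n'(-1)-\kappa W_n(-1)=y_4 .
\end{gather*}
The first and last equations say that
\[
W_n=-\frac1{2\kappa}\int_{-1}^0e^{-\kappa|s-s'|}F(s')\,ds'-\frac{y_4}{2\kappa}e^{-\kappa(s+1)}+ce^{\kappa s}
\]
for some $c$. Eliminating $\eta_n$ leaves $tW_n'(0)+W_n(0)=y_2+\frac12y_3$, in which $c$ has the coefficient $1+t\kappa$. By Lemma \ref{lem:bessel}, $|1+t\kappa|\ge\kappa/C$. Hence the solution is unique and
\[
\sum_{i=0}^2n^{2-i}\sup|\partial_s^iW_n|+n^2|\eta_n|\le C\big(\sup|F|+n^2|y_2|+n|y_3|+n|y_4|\big).
\]
Multiplying by $n^2$ and summing proves the claim.

Thus $\mathbf x\mapsto\mathbf x-D\mathcal G^0(\mathbf x_t)^{-1}\mathcal G(\mathbf x)$ is a contraction of a fixed small ball around $\mathbf x_t$. This gives the zero, its uniqueness in that ball, holomorphy, reality, and the invertibility of $D\mathcal G$. The statement about $-b$ follows from uniqueness. For $b=0$, the coefficient $W_1$ is a multiple of $Z_1$, so $\gamma=W_1(0)/W_1'(0)$. Together with \eqref{eq:bzero}, this yields \eqref{eq:dispersion}.
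\end{proof}

\begin{lemma}\label{lem:smooth}
For $\lambda\in I$ and real $b$, the zero $\mathbf x(\lambda,b)$ defines a smooth function $f$ and a smooth solution of \eqref{eq:field} with $|u|^2=Q$ on $\partial M$. The map $b\mapsto f$ is continuous with values in $C^\infty$.
\end{lemma}

\begin{proof}
For $-1\le s\le-\frac12$ we have $\chi=0$, so $\mathcal G_1=\mathcal G_4=0$ makes each $W_n$ a multiple of $Z_n$. For $n\ge2$ the number $\alpha_n$ is imaginary, and $J_1(\alpha_nr)/J_1(\alpha_nr')$ decays exponentially in $n$ when $r<r'$. The cosine series therefore extends $u$ smoothly to all of $\{r<1-h/2\}$.

Since $f\in C^4$, Schauder theory gives $\Psi\in C^{3,1/2}$ up to the boundary, where $\Psi_r=\lambda(t+o(1))\ne0$. Following Kinderlehrer and Nirenberg \cite{KiN}, we regard $r$ as a function of $(\Psi,z)$ near the boundary. It solves a quasilinear elliptic equation with the oblique boundary condition $1+\lambda^{-2}(1+r_z^2)r_\Psi^{-2}=Qr^2$ on $\{\Psi=1\}$. Schauder estimates bound all its derivatives, locally uniformly in $b$. Continuity in $C^\infty$ follows from continuity in $C^4$ by interpolation.
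\end{proof}

For these solutions, put $R=1+f$. Then $u_z=\Psi_r/(\lambda R)$ on the boundary, and \eqref{eq:beta} gives
\begin{equation}\label{eq:Ubeta}
U=R^{-2}\partial_\theta+ku_z\partial_\zeta,\qquad \beta=\frac kR\cdot\frac{R^{-3}-u_z^2R_{zz}}{1+R_z^2}.
\end{equation}
We use these formulas as definitions when $(\lambda,b)$ is complex. By Proposition \ref{prop:family},
\begin{equation}\label{eq:asymp}
u_z=t+o(1),\qquad R_{zz}=-b\cos\zeta+o(1),\qquad \beta/k=1+bt^2\cos\zeta+o(1).
\end{equation}

\subsection{Cancelling the tension}

\begin{proposition}\label{prop:tension}
For small $h$ there is a holomorphic function $\Gamma:\Lambda\to\{|w|<81\}$ with $\Gamma(\lambda_*)=0$ and with the following property. If $\lambda\in I$, then $\Gamma(\lambda)>0$, the tension of the solution in Lemma \ref{lem:smooth} has a simple zero at $b=\sqrt{\Gamma(\lambda)}$, and $\beta>0$ for this value of $b$.
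\end{proposition}

\begin{proof}
For real parameters,
\[
\mathcal T=2\Big\langle\int_0^R\Big(Qr+\frac{\Psi_r^2-\Psi_z^2-\lambda^2\Psi^2}{\lambda^2r}\Big)dr\Big\rangle .
\]
Let $\mathcal T'$ be the contribution of $r>1-h$, written as an integral over $-1\le s\le0$. Let $\Psi_n(r)$ be the cosine coefficients of $\Psi$ for $r\le1-h$. Then
\begin{equation}\label{eq:Tsum}
\mathcal T=\mathcal T'+(1-h)^2Q+2\mathcal T_0+\sum_{n\ge1}\mathcal T_n,
\end{equation}
where
\begin{align*}
\lambda^2\mathcal T_n&=\int_0^{1-h}\big(\Psi_n'^2-(n^2k^2+\lambda^2)\Psi_n^2\big)\frac{dr}r\\
&=\Big[\frac{\Psi_n\Psi_n'}r-\frac{n^2k^2}{\alpha_n^2}\Big(\Psi_n'^2-\frac{2\Psi_n\Psi_n'}r+\alpha_n^2\Psi_n^2\Big)\Big]_{r=1-h}.
\end{align*}
The second equality is checked by differentiating the bracket and using $(\Psi_n'/r)'=-\alpha_n^2\Psi_n/r$.

In this form, \eqref{eq:Tsum} involves only the values of $\Psi$ in the layer, and so it makes sense for complex $(\lambda,b)$. Since $\Psi$, $h\Psi_r$ and $h\Psi_z$ are bounded there, $\mathcal T'$ and $\mathcal T_0$ are $O(h)$. For $n\ge1$ we have $\Psi_n=hbW_n(-1)$ and $\Psi_n'=bW_n'(-1)$ at $r=1-h$. Hence
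\[
\sum_{n\ge2}|\mathcal T_n|\le Ch^2\sum_{n\ge2}\big(|W_n'(-1)|^2+n^2|W_n(-1)|^2\big)=O(h^2),\qquad \mathcal T_1=-\frac{b^2}{j^2}+o(1).
\]
Thus $\mathcal T$ extends holomorphically to $\Lambda\times\{|b|<10\}$. It is even in $b$, and
\[
\mathcal T(\lambda,b)=1+t^2-b^2/j^2+o(1).
\]
For $b=0$, the formula for $\mathcal T_0$ applies on the whole interval $[0,1]$ and gives the exact value
\begin{equation}\label{eq:cyltension}
\mathcal T(\lambda,0)=1+t^2+2t/\lambda .
\end{equation}

We have $j^2|1+t^2|<5j^2<81$. By Rouch\'e's theorem, $\mathcal T$ has exactly one zero $\Gamma(\lambda)$ as a function of $b^2$ in the disc of radius $81$. This zero is simple, holomorphic in $\lambda$, and equal to $j^2(1+t^2)+o(1)$. It is real on $I$ by uniqueness, and it vanishes at $\lambda_*$ by \eqref{eq:cyltension}. Finally, $jt^2\sqrt{1+t^2}<0.7$ for $0<t<\frac25$, so \eqref{eq:asymp} gives $\beta>0$.
\end{proof}

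\section{Generic nondegeneracy}\label{sec:nondeg}

For $(\lambda,b)\in\Lambda\times\{|b|<10\}$, the functions of Proposition \ref{prop:family} define a complex metric $g=dr^2+r^2d\theta^2+k^{-2}d\zeta^2$ on $M$, with volume form $k^{-1}r\,dr\wedge d\theta\wedge d\zeta$. Its Hodge star $\star_g$ is given by the usual algebraic formulas. We thus obtain the operator $T_g$ on complex-valued forms.

A tensor has \emph{weight} $m$ if $\mathcal L_{\partial_\theta}$ acts on it as multiplication by $im$. For $m\ge1$, consider pairs of weight $m$ consisting of a $1$-form $v\in H^1(M)$ and a function $\xi\in H^{3/2}(\partial M)$. With $U$ and $\beta$ from \eqref{eq:Ubeta}, put
\[
P_m(v,\xi)=\Big(dv-\lambda\star_gv,\quad d\star_gv,\quad \iota^*{\star_g}v-d\big(\xi\,U\iprod(d\theta\wedge d\zeta)\big),\quad v(U)-\beta\xi\Big).
\]
The first two components are taken in $L^2(M)$, and the last two in $H^{1/2}(\partial M)$. The operators $T_g$ and $P_m$ act between fixed Hilbert spaces and depend holomorphically on $(\lambda,b)$. We call $(\lambda,b)$ \emph{nondegenerate} if
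\[
\ker T_g=0,\qquad \dim\ker P_1\le1,\qquad \ker P_m=0\quad\text{for all }m\ge2 .
\]
The exception for $m=1$ accounts for translations.

\begin{lemma}\label{lem:semi}
For small $h$, the operators $T_g$ and $P_m$, $m\ge1$, have closed range and finite-dimensional kernel for all $(\lambda,b)$.
\end{lemma}

\begin{proof}
Equip $M$ with the flat metric $g_h=dx^2+dy^2+h^2d\zeta^2$, for which $\partial M$ is convex. The Gaffney--Friedrichs identity \cite{Sc} gives $\|\nabla\omega\|\le\|d\omega\|+\|d\star_{g_h}\omega\|$ in $L^2(g_h)$ for forms of degree $1$ or $2$ with $\iota^*\omega=0$. Since $f/h$ and $f'/h$ are $O(h)$ and $hk=1+o(1)$, we have $|\star_g-\star_{g_h}|=o(1)$ pointwise. Absorbing the difference, and subtracting an extension of $\iota^*\omega$ in the general case, we obtain
\begin{equation}\label{eq:gaffney}
\|\omega\|_1\le C\big(\|d\omega\|_0+\|d\star_g\omega\|_0+|\iota^*\omega|_{1/2}+\|\omega\|_0\big).
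\end{equation}
Here and in the rest of this proof, $C$ may depend on $h$ and $m$. In particular, $\|B\|_1\le C(\|T_gB\|_0+\|B\|_0)$ on $H^1_\Sigma$.

Now let $\mathcal N=\|P_m(v,\xi)\|+\|v\|_0+|\xi|_{1/2}$. By Cartan's formula, $d(v(\partial_\theta))=imv-\partial_\theta\iprod dv$, so $|v(\partial_\theta)|_{1/2}\le C\mathcal N$. By \eqref{eq:asymp}, $U^\zeta$ has no zeros. The fourth component of $P_m$ therefore bounds $|v(\partial_\zeta)|_{1/2}$, and \eqref{eq:gaffney} gives $\|v\|_1\le C\mathcal N$. The third component then bounds $|\partial_\zeta\xi|_{1/2}$, so $|\xi|_{3/2}\le C\mathcal N$. Both operators are thus bounded below up to compact terms, which implies the lemma.
\end{proof}

\begin{lemma}\label{lem:explicit}
For small $h$, the point $(\lambda_*,0)$ is nondegenerate.
\end{lemma}

\begin{proof}
Here $f=0$, $U=\partial_\theta+kt\partial_\zeta$ and $\beta=k$. We may therefore treat each Fourier mode $e^{i(m\theta+n\zeta)}$ separately. By the symmetry $(\theta,\zeta)\mapsto(-\theta,-\zeta)$, we may assume $m\ge0$. Write $\lambda=\lambda_*$ and $\alpha=\alpha_{|n|}$. Note that $\alpha\ne0$ and $J_m(\alpha)\ne0$. For $|n|\ne1$ this holds because $\alpha$ is not real. For $|n|=1$ it follows from $\alpha=j+O(h)$ if $m\ne1$, and from \eqref{eq:dispersion} if $m=1$.

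Let $v\ne0$ solve $dv=\lambda\star_gv$ in this mode. Its axial component $v_z$ solves the Helmholtz equation and is thus a multiple of $J_m(\alpha r)$. The other components, in the orthonormal frame, are
\[
v_r=\frac i{\alpha^2}\Big(nk\,\partial_r+\frac{\lambda m}r\Big)v_z,\qquad v_\theta=-\frac1{\alpha^2}\Big(\lambda\,\partial_r+\frac{nkm}r\Big)v_z .
\]
If $m=n=0$, this is a multiple of Lundquist's field. Its flux is not zero, so it does not contribute to $\ker T_g$. Otherwise, normalize $v_z(1)=1$ and put
\[
G=G_m(\alpha),\qquad \mu=\frac m{\lambda-nk},\qquad \omega=m+nkt .
\]
Then $v_r=i(\mu-nkG)$ and $v_\theta=\lambda G-\mu$ at $r=1$. Since $t=-i+o(1)$ and $\arg k=o(1)$, we have $|\omega|\ge\frac12(m+|nk|)>0$. The boundary conditions in $P_m$ read $v_r=i\omega k\xi$ and $v_\theta+tv_z=k\xi$. Set
\[
\Theta=nkG-\mu,\qquad \Delta=t+\lambda G-\mu+\Theta/\omega .
\]
The mode contributes to $\ker T_g$ only if $\Theta=0$. It contributes one dimension to $\ker P_m$ if $\Delta=0$, and nothing otherwise. We show that $\Theta\neq0$ always, and that $\Delta\neq0$ for $m\ge1$ unless $(m,n)=(1,0)$.

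\textbf{Case 1: $n=0$ and $m\ge1$.} Here $\Theta=-m/\lambda\ne0$. Put $y_m=J_m(\lambda)/J_1(\lambda)$. By the choice of $\lambda_*$ we have $2/\lambda=-(t+t^{-1})$, so
\[
y_0=t,\qquad y_1=1,\qquad y_{m+1}=-m(t+t^{-1})y_m-y_{m-1}.
\]
This expresses $y_m$, $m\ge1$, as a Laurent polynomial in $t$ with lowest term $(-1)^{m-1}(m-1)!\,t^{1-m}$. Hence
\[
y_m\Delta=y_{m+1}+\Big(t+\frac{m+1}2(t+t^{-1})\Big)y_m
\]
is a Laurent polynomial in $t$ with rational coefficients. Its coefficient of $t^{-m}$ is $(-1)^m(m-1)!\,(m-1)/2$, which is not zero for $m\ge2$. By Siegel's theorem \cite{Si}, $J_0(w)$ and $J_1(w)$ are algebraically independent for every algebraic $w\neq0$. If $t$ were algebraic, then $\lambda=-2/(t+t^{-1})$ would be algebraic too, contradicting this theorem. So $t$ is transcendental, and $\Delta\ne0$ for $m\ge2$.

In the remaining cases $n\ne0$, and the lower bound for $\omega$ gives
\begin{equation}\label{eq:Delta}
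\Delta=t+\lambda G\,(1+O(h))-\mu\,(1+O(h)).
\end{equation}
If $|n|\ge2$, then $-\alpha^2=(n^2-1)\lambda^2(1+O(h^2))$. If $|n|=1$ and $m\ge2$, then $\alpha=j+O(h)$ and $j<j_{2,1}\le j_{m,1}$. In both situations, every denominator in \eqref{eq:G} has argument $o(1)$ and modulus at least $j_{m,l}^2/C$. By \eqref{eq:Grec},
\begin{equation}\label{eq:Gbound}
0<|G_m(\alpha)|\le\frac C{m+1},\qquad \arg G_m(\alpha)=o(1).
\end{equation}

\textbf{Case 2: $|n|\ge2$, or $n=-1$ and $m\ge2$.} Here $-\mu=\frac m{(n-1)\lambda}(1+O(h^2))$. After multiplication by the sign of $n$, the term $nkG$ has positive real part and $-\mu$ has nonnegative real part. So $\Theta\ne0$. Suppose that $\Delta=0$. The last two terms in \eqref{eq:Delta} then have a bounded sum, and by \eqref{eq:Gbound} they have a bounded product. Hence both are bounded. Their arguments are $o(1)$ modulo $\pi$, so $\im t=o(1)$. This contradicts $t=-i+o(1)$.

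\textbf{Case 3: $|n|=1$ and $m\le1$.} For $m=0$ we have $\Theta=nkG_0(\alpha)\ne0$. For $m=1$, formulas \eqref{eq:Grec} and \eqref{eq:dispersion} give $|G|\ge1/(Ch)$, while $\mu=O(1/h)$. The terms containing $G$ therefore dominate both $\Theta$ and $\Delta$.

\textbf{Case 4: $n=1$ and $m\ge3$.} Now $\mu=m(\lambda+k)/\alpha^2$ and $\lambda-k=O(h)$. By \eqref{eq:Grec} and \eqref{eq:Delta}, both $\Theta$ and $\Delta$ equal
\[
-\frac\lambda{\alpha^2G_{m-1}(\alpha)}+O(m).
\]
By \eqref{eq:Gbound}, the first term has modulus at least $m/(Ch)$.

\textbf{Case 5: $n=1$ and $m=2$.} Applying \eqref{eq:Grec} twice and then \eqref{eq:dispersion}, we find
\[
G=\frac4{\alpha^2}-\frac{t^2}{\lambda t+1+2t^2},\qquad \frac{4\lambda}{\alpha^2}-\mu=\mu-\frac{4k}{\alpha^2}=\frac2{\lambda+k}.
\]
Thus $\Theta=-t+O(h)\neq0$ and $\Theta/\omega=-1/\lambda+O(h^2)$. It follows that
\[
\Delta=\frac{t(1+2t^2)}{\lambda t+1+2t^2}+\frac2{\lambda+k}-\frac1\lambda+O(h^2)=\frac{1+2t^2}\lambda+O(h^2).
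\]
This is not zero, because $t^2=-1+o(1)$.
\end{proof}

\begin{proposition}\label{prop:nondeg}
For small $h$, the point $(\lambda,\sqrt{\Gamma(\lambda)})$ is nondegenerate for all but countably many $\lambda\in I$.
\end{proposition}

\begin{proof}
Let $P$ be one of the countably many families $T_g,P_1,P_2,\dots$. At a given parameter value, split the domain into the kernel and its orthogonal complement, and the target into the range and its orthogonal complement. By Lemma \ref{lem:semi}, the block which maps the complement of the kernel to the range is invertible, and it remains so nearby. Eliminating this block identifies $\ker P$ with the kernel of a holomorphic family of linear maps on a finite-dimensional space. Hence $\dim\ker P$ is upper semicontinuous, and on any holomorphic disc of parameters it equals its minimum outside a discrete set.

Let $d_*$ be the value of $\dim\ker P$ at $(\lambda_*,0)$. The zeros of $\Gamma$ are discrete, and $\Gamma(\lambda_*)=0$. We can thus choose $\lambda_1$ near $\lambda_*$ such that $\Gamma(\lambda_1)\ne0$ and $\dim\ker P\le d_*$ at both points $(\lambda_1,\pm\sqrt{\Gamma(\lambda_1)})$. Join a given $\lambda_0\in I$ to $\lambda_1$ by a chain of overlapping discs in $\Lambda\setminus\Gamma^{-1}(0)$, and continue $\sqrt\Gamma$ along it. The minima of $\dim\ker P(\lambda,\sqrt{\Gamma(\lambda)})$ on consecutive discs agree. So $\dim\ker P\le d_*$ near $\lambda_0$, outside a discrete set. The proposition now follows from Lemma \ref{lem:explicit}.
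\end{proof}

\section{Inverting the linearized problem}\label{sec:linear}

From now on we fix a small $h$ and a value $\lambda\in I$ as in Proposition \ref{prop:nondeg}, and we put $b_0=\sqrt{\Gamma(\lambda)}$. Constants may depend on these choices.

Let $\sigma(x,y,\zeta)=(x,-y,-\zeta)$, and let $\mathcal E$ be the space of real $\sigma$-invariant functions in $C^\infty(\T^2)$. As a direct summand of $C^\infty(\T^2)$, it is a tame Fr\'echet space. If $f\in\mathcal E$, then $\sigma$ is an orientation-preserving isometry of $g$. Uniqueness in Lemma \ref{lem:field} gives $\sigma^*u=-u$, so $|u|^2$ is $\sigma$-invariant.

For $p=(f,k,Q,\tau,\delta)\in\mathcal E\times\R^4$, define
\[
\mathcal F(p)=\Big(|u|^2\big|_{\partial M}-Q-\tau\cos\theta,\ \ \langle f\rangle,\ \ \langle f\cos\theta\rangle,\ \ 2h^{-2}\langle f\cos\zeta\rangle,\ \ \delta\Big)\in\mathcal E\times\R^4 .
\]
The solutions in Lemma \ref{lem:smooth} form a continuous curve $p(b)=(f,k,Q,0,0)$. Let $p_0=p(b_0)$. Since $T_g$ is injective at $p_0$, the map $\mathcal F$ is defined and smooth tame near $p_0$, and
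\begin{equation}\label{eq:curve}
\mathcal F(p(b))=(0,0,0,b,0).
\end{equation}

\begin{lemma}\label{lem:injective}
The derivative $D\mathcal F(p_0)$ is injective.
\end{lemma}

\begin{proof}
Let $(\dot f,\dot k,\dot Q,\dot\tau,\dot\delta)$ lie in the kernel. Then $\dot\delta=0$. Differentiating the identity of Lemma \ref{lem:balance} at $p_0$, where $|u|^2=Q$ on the boundary, gives $\dot\tau\int\cos\theta\,\nu_x\,dS=0$. At $p_0$,
\begin{equation}\label{eq:positive}
\int_{\partial M}\cos\theta\,\nu_x\,dS=\int_{\T^2}a\cos^2\theta\,d\theta\,d\zeta>0,
\end{equation}
so $\dot\tau=0$.

The linearization in Lemma \ref{lem:variation} commutes with rotations in $\theta$, and the variations of $k$ and $Q$ have weight zero. For $m\ge1$, the component $\dot f_m$ of weight $m$ therefore gives an element $(v,a\dot f_m)$ of $\ker P_m$. Hence $\dot f_m=0$ for $m\ge2$. Translating the solution in $x$ and $y$ produces an element $(v,ae^{i\theta})$ of $\ker P_1$, which must span this kernel. So $\dot f_1$ is a constant multiple of $e^{i\theta}$. Since $\dot f$ is real and $\sigma$-invariant and $\langle\dot f\cos\theta\rangle=0$, the multiple is zero.

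Thus $\dot f$ is an even function of $\zeta$ without the modes $1$ and $\cos\zeta$. For small $\varepsilon$, consider the parameters $(f+\varepsilon\dot f,k+\varepsilon\dot k,Q+\varepsilon\dot Q)$. The corresponding field $u$ is axisymmetric by uniqueness. The function $\Psi=ru_\theta$ is even in $\zeta$, regular on the axis, and equal to $1$ on the boundary. Since $b_0\ne0$, the ansatz \eqref{eq:ansatz} with $b=b_0$ turns these data into a smooth curve $\mathbf x_\varepsilon$ through $\mathbf x(\lambda,b_0)$. Along it, $\mathcal G_1$, $\mathcal G_2$ and $\mathcal G_4$ vanish identically, and $\mathcal G_3$ vanishes to second order in $\varepsilon$. As $D\mathcal G$ is invertible, $\dot{\mathbf x}=0$. Hence $\dot f$, $\dot k$ and $\dot Q$ vanish.
\end{proof}

\subsection{The leading part}
Put $[p]_\ell=1+\|f\|_{C^{\ell+d}}$. By tameness, we can choose the integer $d$ and a neighborhood $\mathcal U$ of $p_0$ with the following properties. On $\mathcal U$, the quantity $[p]_1$ is bounded, and $\beta$ is bounded below by a positive constant. Moreover, the $C^{\ell+1}$-norms of $g$, $u$, $U$, $\beta$, $a^{\pm1}$ and of the derivatives of $\mathcal F$ in $k,Q,\tau,\delta$ are $\lesssim[p]_\ell$. Here and below, $\lesssim$ allows a constant which depends on $\ell$ but not on $p\in\mathcal U$.

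Given $\xi\in C^\infty(\T^2)$, let $\phi$ be the solution with mean value zero of the Neumann problem
\begin{equation}\label{eq:neumann}
\int_M d\phi\cdot d\psi\,dV_g=-\int_{\T^2}\xi\,U\psi\,d\theta\,d\zeta\qquad\text{for all }\psi\in C^\infty(M).
\end{equation}
Thus $\phi$ is harmonic, and $\iota^*{\star}d\phi=\iota^*{\star}v$ for the form $v$ of Lemma \ref{lem:variation}. We define
\[
L_p\xi=\beta\xi-U\phi,\qquad E_\ell=|\xi|_\ell+\|\phi\|_{\ell+1}.
\]
The proof of the next lemma uses the elliptic regularization of Kohn and Nirenberg \cite{KoN}.

\begin{lemma}\label{lem:model}
For $p\in\mathcal U$, the operator $L_p$ is bijective on $C^\infty(\T^2)$ and on $\mathcal E$. For integers $\ell\ge1$,
\begin{equation}\label{eq:tameL}
E_\ell\lesssim|L_p\xi|_\ell+[p]_\ell\,|L_p\xi|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Taking $\psi=\phi$ in \eqref{eq:neumann} gives
\begin{equation}\label{eq:coercive}
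\int_{\T^2}\xi\,L_p\xi=\int_{\T^2}\beta\xi^2+\int_M|d\phi|^2dV_g ,
\end{equation}
and hence $E_0\lesssim|L_p\xi|_0$.

Write the left side of \eqref{eq:neumann} as $\int_M(\mathsf A\,d\phi)\psi\,dV_0$. Here $dV_0$ is the standard volume form of $M$, and the tensor $\mathsf A=g^{-1}\,dV_g/dV_0$ turns $1$-forms into vector fields. Let $\partial$ be a product of $\ell$ Lie derivatives along $\partial_\theta$ and $\partial_\zeta$. These two fields are smooth on $M$, tangent to $\partial M$, and preserve $dV_0$ and $d\theta\,d\zeta$. Define two vector fields and a function by
\[
R_1=\partial(\mathsf A\,d\phi)-\mathsf A\,d\partial\phi,\qquad R_2=\partial(\xi U)-(\partial\xi)U,\qquad R_3=[\partial,\beta]\xi-[\partial,U]\phi .
\]
Take $\psi=\partial\partial\phi$ in \eqref{eq:neumann} and integrate by parts. Combining the result with $\partial L_p\xi=\beta\,\partial\xi-U\partial\phi+R_3$, we obtain
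\[
\int_{\T^2}\beta(\partial\xi)^2+\int_M|d\partial\phi|^2dV_g=\int_{\T^2}(\partial L_p\xi-R_3)\,\partial\xi-\int_MR_1(\partial\phi)\,dV_0-\int_{\T^2}R_2(\partial\phi).
\]
By the trace and Poincar\'e inequalities, the last integral is $\lesssim|R_2|_{1/2}\|d\partial\phi\|_0$ in modulus. Therefore
\begin{equation}\label{eq:tangential}
|\partial\xi|_0+\|\partial\phi\|_1\lesssim|L_p\xi|_\ell+\|R_1\|_0+|R_2|_{1/2}+|R_3|_0 .
\end{equation}
In each term of the three remainders, at least one derivative falls on a coefficient. By the Leibniz rule, the trace theorem and interpolation,
\[
\|R_1\|_0+|R_2|_{1/2}+|R_3|_0\lesssim\sum_{i=1}^\ell[p]_i\,E_{\ell-i+1/2}\lesssim E_{\ell-1/2}+[p]_\ell\,E_{1/2}.
\]
Summed over $\partial$ and together with $E_0$, the left side of \eqref{eq:tangential} controls $|\xi|_\ell+|\phi|_{\ell+1/2}$. The standard estimate for the Dirichlet problem, in the tame form obtained as in Lemma \ref{lem:field}, is $\|\phi\|_{\ell+1}\lesssim|\phi|_{\ell+1/2}+[p]_\ell\|\phi\|_1$. It follows that
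\[
E_\ell\lesssim|L_p\xi|_\ell+E_{\ell-1/2}+[p]_\ell\,E_{1/2}.
\]
The middle term is absorbed by means of $E_{\ell-1/2}\le\varepsilon E_\ell+C_{\ell,\varepsilon}E_0$. For $\ell=1$ the last term is absorbed as well, so $E_1\lesssim|L_p\xi|_1$. This proves \eqref{eq:tameL}, and with it injectivity.

For surjectivity, note that $L_p:H^{\ell+1}\to H^\ell$ is bounded for all $\ell\ge0$, by regularity for the Neumann problem. For $\varepsilon>0$, the operator $L_p-\varepsilon(\partial_\theta^2+\partial_\zeta^2):H^{\ell+2}\to H^\ell$ is therefore Fredholm of index zero. It is injective by \eqref{eq:coercive}, and so it is bijective on $C^\infty(\T^2)$. The added term is nonnegative and commutes with $\partial$. Hence the proof of \eqref{eq:tameL} applies to this operator, with constants independent of $\varepsilon$, and we can let $\varepsilon\to0$. Finally, $L_p$ commutes with $\sigma$, because $\sigma$ preserves $g$ and $\beta$ and reverses $U$.
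\end{proof}

\subsection{The full derivative}

\begin{proposition}\label{prop:inverse}
For $p$ in a neighborhood of $p_0$, the derivative $D\mathcal F(p)$ is invertible, and the inverses form a smooth tame family.
\end{proposition}

\begin{proof}
Let $\xi=a\dot f$ and $v$ be as in Lemma \ref{lem:variation}, and put $w=v-d\phi$. The variation of $|u|^2$ on $\partial M$ is then
\[
-2L_p\xi+2w(U).
\]
The $2$-form $\star w$ is closed and satisfies $\iota^*{\star}w=0$ and $dw-\lambda\star w=\lambda\star d\phi$. Its flux is the same through all discs $\{\zeta=\mathrm{const}\}$. Averaging over $\zeta$ and using Lemma \ref{lem:variation}, we see that the flux is $\lesssim E_0$. Hence $\star(w-cu)\in H^1_\Sigma$ for a constant $c$ with $|c|\lesssim E_0$. Applying \eqref{eq:tameT} to this form and taking traces gives
\begin{equation}\label{eq:gain}
|w(U)|_{\ell+1/2}\lesssim E_\ell+[p]_\ell\,E_0 .
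\end{equation}

On $\mathcal E\times\R^4$, with the norms $|(\dot f,\dot c)|_\ell=|\dot f|_\ell+|\dot c|$, put
\[
\mathcal M_p(\dot f,\dot c)=\big(-2L_p(a\dot f),\ \dot c\big),\qquad K_p=D\mathcal F(p)\,\mathcal M_p^{-1}-\mathrm{id}.
\]
By Lemma \ref{lem:model}, $\mathcal M_p^{-1}$ is a continuous and tame family. The difference $D\mathcal F(p)-\mathcal M_p$ consists of the term $2w(U)$ and of terms of finite rank. So \eqref{eq:tameL} and \eqref{eq:gain} imply
\begin{equation}\label{eq:K}
|K_py|_{\ell+1/2}\lesssim|y|_\ell+[p]_\ell\,|y|_1,\qquad \ell=1,2,\dots
\end{equation}
Thus $K_p$ extends to a compact operator on the $H^1$-completion of $\mathcal E\times\R^4$. By interpolation, it maps $H^\ell$ to $H^{\ell+1/2}$ for all real $\ell\ge1$. In particular, $y\in H^1$ is smooth whenever $y+K_py$ is smooth. By Lemma \ref{lem:injective}, $\mathrm{id}+K_{p_0}$ is injective on $H^1$.

We claim that $|y|_1\le C|y+K_py|_1$ for all $p$ near $p_0$. Otherwise there are $p_n\to p_0$ and $y_n$ with $|y_n|_1=1$ and $y_n+K_{p_n}y_n\to0$ in $H^1$. By \eqref{eq:K}, the sequence $K_{p_n}y_n$ is bounded in $H^{3/2}$. A subsequence of $y_n$ therefore converges in $H^1$ to some $y\ne0$. The operators $K_{p_n}$ are uniformly bounded on $H^1$ and converge to $K_{p_0}$ on smooth elements. Hence $y+K_{p_0}y=0$, a contradiction.

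By the Fredholm alternative, $\mathrm{id}+K_p$ is bijective on $H^1$, and hence on $\mathcal E\times\R^4$, for all $p$ near $p_0$. Combining \eqref{eq:K} with $|K_py|_\ell\le\varepsilon|K_py|_{\ell+1/2}+C_{\ell,\varepsilon}|K_py|_1$ and with the claim gives
\[
|y|_\ell\lesssim|y+K_py|_\ell+[p]_\ell\,|y+K_py|_1 .
\]
Thus $D\mathcal F(p)^{-1}=\mathcal M_p^{-1}(\mathrm{id}+K_p)^{-1}$ satisfies tame estimates. As recalled in Section \ref{sec:prelim}, it is then smooth tame.
\end{proof}

\section{Closing the tube}\label{sec:closing}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Dilations and reflections of $\R^3$ multiply $\lambda$ by arbitrary nonzero real numbers. It is therefore enough to treat the value fixed in Section \ref{sec:linear}.

By Proposition \ref{prop:inverse} and the Nash--Moser theorem, $\mathcal F$ has a smooth local inverse at $p_0$. For $(b,\delta)$ near $(b_0,0)$, set
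\[
p(b,\delta)=\mathcal F^{-1}(0,0,0,b,\delta).
\]
The corresponding field solves \eqref{eq:field} and satisfies
\[
|u|^2=Q+\tau\cos\theta\qquad\text{on }\partial M .
\]
By \eqref{eq:curve} and the continuity statement in Lemma \ref{lem:smooth}, we have $p(b,0)=p(b)$ for $b$ near $b_0$. The tension \eqref{eq:tension} of $p(b,\delta)$ is continuous in $(b,\delta)$. For $\delta=0$ it has a simple zero at $b_0$, by Proposition \ref{prop:tension}. By the intermediate value theorem, for all small $\delta$ there is $b(\delta)$ at which the tension vanishes, with $b(\delta)\to b_0$ as $\delta\to0$. For these parameters, Lemma \ref{lem:balance} reads
\[
\tau\int_{\partial M}\cos\theta\,\nu_x\,dS=0 .
\]
The integral is positive by \eqref{eq:positive} and continuity. So $\tau=0$, and $|u|^2$ equals the positive constant $Q$ on the boundary.

Now take $\delta=1/N$ with $N$ large. The map \eqref{eq:embedding} embeds the $N$-fold cover of $\{r\le1+f\}$ in $\R^3$. Its image is the closure of a smoothly bounded solid torus $\Omega$, on which $u/\sqrt Q$ solves \eqref{eq:main}. The deck transformation $\zeta\mapsto\zeta+2\pi$ becomes a rotation by $2\pi/N$, which proves (1). Property (3) follows from $\beta>0$ and \eqref{eq:beta}.

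To prove (2), note that by \eqref{eq:asymp} the boundary of the straight tube has Gauss curvature $b_0\cos\zeta+o(1)$. For large $N$, the Gauss curvature of $\partial\Omega$ is thus positive on the $N$ circles $\zeta\in2\pi\mathbb Z$ and negative on the $N$ circles $\zeta\in\pi+2\pi\mathbb Z$. The former lie in $N$ distinct components of the set of positive curvature. Each of these components is contained in an open wedge of angle $2\pi/N$ around the axis of rotation, so their centroids are the vertices of a regular $N$-gon. A connected group of isometries preserving $\Omega$ preserves each component and fixes its centroid, and is therefore trivial. Since the symmetry group of $\Omega$ is a compact Lie group, it is finite.
\end{proof}

\end{document}
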